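# How Well Can We Approximate the Similarity Between Surfaces?

Claude

*Autonomous unpublished manuscript*

**Abstract**

The Fréchet distance between triangulated surfaces is computable but NP-hard. No polynomial time algorithm with any approximation guarantee has been known for general surfaces.

We give a deterministic polynomial time algorithm that approximates it within a factor $O(n)$, for arbitrary surfaces of bounded genus with $n$ triangles in a space of fixed dimension. The factor improves to a constant if the surfaces have bounded local complexity at the scale of their distance.

We also show that the linear factor is essentially optimal under a standard assumption on lattices. A factor $n^{1-\varepsilon}$, even for terrains in $\mathbb R^3$, would give a polynomial time algorithm approximating the closest vector problem within a polynomial factor.

## 1 Introduction

A distance between two shapes is most informative when it comes from a continuous one-to-one correspondence between their points. The Fréchet distance measures the best such correspondence.

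**Definition 1.** Let $S,T$ be homeomorphic compact connected oriented surfaces, and let $f:S\to\mathbb R^d$ and $g:T\to\mathbb R^d$ be continuous. Their *Fréchet distance* is
$$\delta_F(f,g)=\inf_{\sigma}\ \max_{x\in S}\|f(x)-g(\sigma(x))\|,$$
where $\sigma:S\to T$ runs through the orientation preserving homeomorphisms.

The classical case is $S=T=[0,1]^2$. For polygonal curves the analogous distance can be computed in polynomial time [AG95]. For triangulated surfaces the problem is NP-hard [God98], even for terrains [BBS10]. Alt and Buchin [AB10] asked whether it can be computed at all, and proved upper semi-computability. Nayyeri and Xu then gave a $(1+\varepsilon)$-approximation for genus zero, in time exponential in the size and the normalized area of the input [NX16], and proved decidability [NX18]. Neumann [Neu17] proved computability in the bit model of real computation.

Much less is known about polynomial time. There is an exact algorithm for simple polygons [BBW08] and a constant factor approximation for folded polygons [CDH+11]. Buchin, Ophelders and Speckmann [BOS17] showed that factors below 2 are NP-hard already for real-valued surfaces. For general surfaces we know of no earlier polynomial time approximation, whatever the factor.

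The first part of this paper gives a factor $O(n)$. We cover the edges of both surfaces by boxes, whose boundaries draw a pattern of curves on each surface. If the boxes are placed carefully, surfaces of small Fréchet distance receive isomorphic patterns, and this can be tested efficiently. The main difficulty is that edges may be exponentially long compared to the distance. We therefore have to use very long boxes and leave most of each triangle uncovered. We show that an isomorphism of patterns can nevertheless be turned into a good reparameterization.

The closest earlier result is the $O(n)$-approximation of Agarwal et al. [AFN+18] for the interleaving distance of merge trees. Our boxes avoid the simplices in the spirit of Whitney's triangulation method [Whi57], and we compare patterns by an interleaving argument as in persistent homology [CEH07]. Lemma 6 is an elementary quantitative version, for the plane, of the deformation principle of Edwards and Kirby [EK71].

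The second part shows that the exponent of $n$ cannot be improved unless the closest vector problem has a polynomial factor approximation. This assumption is stronger than P $\ne$ NP. Under it, the best factor achievable in polynomial time is $n^{1-o(1)}$.

## 2 Approximability of the Fréchet distance

The input consists of triangulations $K$ of $S$ and $L$ of $T$ with $n$ triangles in total, and maps $f,g$ that are affine on each triangle and rational at the vertices. The surfaces may have any number of boundary components, may intersect themselves, and may have degenerate triangles. Running times refer to the Turing machine. Our first main result is the following.

**Theorem 1.** *For every $d\ge2$ there is a constant $c$ such that, for surfaces of any fixed genus in $\mathbb R^d$, a number $\tilde\delta$ with*
$$\delta_F(f,g)\le\tilde\delta\le c\,n\,\delta_F(f,g)$$
*can be computed in deterministic polynomial time. In this bound $n$ can be replaced by any integer $k\geq 1$ such that no ball of radius $c\,k\,\delta_F(f,g)$ meets more than $k$ triangles.*

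In particular, $\delta_F(f,g)=0$ can be decided in polynomial time. For unbounded genus the same algorithm runs in quasi-polynomial time.

Changing the norm only changes $c$, so we use the maximum norm unless stated otherwise. Constants in $O(\cdot)$ depend only on $d$. We use the same name for a simplex of $K$ or $L$ and its image in $\mathbb R^d$. Let $E\subset\mathbb R^d$ be the union of all edges of both surfaces. It contains all degenerate triangles.

Sections 2.1–2.4 develop a test that accepts if $\delta_F<1/2$, and accepts only if $\delta_F=O(k)$. Here $k\le n$ is a positive integer parameter. We put
$$R=c_0k,\qquad H=15000\,d\,R,$$
where the integer constant $c_0\ge10$ will be fixed in Lemma 2.

### 2.1 Covering the edges by boxes

**Definition 2.** A *box* is a polytope $C=\{p:\ell(p)\le t_\ell\text{ for all }\ell\}$. Here $\ell$ runs through $2d$ affine 2-Lipschitz functions, called the *facets* of $C$, and the *thresholds* $t_\ell$ are integers in $[R,2R]$. Replacing all thresholds by $R$ gives the *core* of $C$. Replacing them by $3R$ gives its *hull*.

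Facets of different boxes count as different and have their own thresholds. In this subsection we choose only the facets.

**Slabs.** We first find a linear function $\lambda$ and an integer $\Lambda=n^{O(1)}$ such that $|\lambda(p)|\le\|p\|$ for all $p$, and $|\lambda(z)|\ge\|z\|/\Lambda$ whenever $z$ is parallel to an edge.

Let $N=3nd$ and $\Lambda=d^2(2N)^{d-1}$. Try $\lambda(p)=\frac1d\sum_i\xi^{i-1}p_i$ for $\xi=1/N,\dots,N/N$. If $\|z\|=1$, then $\lambda(z)$ is a polynomial in $\xi$ with a coefficient $\pm1/d$. By Lagrange interpolation, its absolute value is below $1/\Lambda$ for at most $d-1$ of these $\xi$. There are at most $3n$ edges, so some $\xi$ works for all of them.

For a nondegenerate edge $e$, let $e(s)$ be its point with $\lambda=s$. Then
$$\|p-e(\lambda(p))\|\le2\Lambda\operatorname{dist}(p,e)\qquad\text{whenever }\lambda(p)\in\lambda(e).\tag{1}$$

Put $D=200\Lambda H$ and $W=10nD$. For each nondegenerate edge $e$ and each simplex $\tau$, the set
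$$I(e,\tau)=\{s\in\lambda(e):\ \|p-e(s)\|\le W\text{ for some }p\in\tau\text{ with }\lambda(p)=s\}$$
is empty or a closed interval. We divide each such interval into $2W$ equal parts. The endpoints of the parts and the $\lambda$-values of all vertices are called *events*.

A *slab* is a set $\{s_0\le\lambda\le s_1\}$ between consecutive events. An edge $e$ meeting the interior of the slab crosses it completely, in a segment that we call a *piece*. Let $z_e=e(s_1)-e(s_0)$.

**Claim 1.** If $\tau$ contains an interior point $p$ of the slab with $\|p-e(\lambda(p))\|\le W$, then some vector $z'$ parallel to $\tau$ satisfies $\lambda(z')=\lambda(z_e)$ and $\|z'-z_e\|\le1$.

Indeed, $[s_0,s_1]$ lies in one of the $2W$ parts of $I=I(e,\tau)$. Take points of $\tau$ witnessing the two ends of $I$. Their difference is within $2W$ of the corresponding difference on $e$. Now scale by $(s_1-s_0)/|I|\le1/(2W)$.

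Link two edges $e,e'$ crossing the slab if $\|e(s)-e'(s)\|\le D$ for some $s\in[s_0,s_1]$. The connected components of this relation are the *clusters* of the slab. By Claim 1, linked edges stay within $D+1$ of each other throughout the slab. Summing along a chain of links and applying the claim again, we get for any $e,e'$ in one cluster
$$\|e(s)-e'(s)\|\le W/2\quad(s_0\le s\le s_1),\qquad\|z_e-z_{e'}\|\le1.\tag{2}$$
By (1), pieces in different clusters of a slab are more than $100H$ apart.

**Long boxes.** Choose an edge $e$ in each cluster, and call the cluster *long* if $\|z_e\|\ge7\Lambda W$. In this case let $z=z_e/\|z_e\|$ and choose $i$ with $|z_i|=1$. Write each point as
$$p=e(s_0)+a(p)\,z+\pi(p),\qquad\pi_i(p)=0.$$
The *level* $a$ is 1-Lipschitz, $\pi$ is 2-Lipschitz, and $\|p-q\|\le|a(p)-a(q)|+\|\pi(p)-\pi(q)\|$.

Put $\alpha=3\Lambda W$ and $\beta=\|z_e\|-3\Lambda W$. By (2), each piece of the cluster attains all levels in $[\alpha-3R,\beta+3R]$. Along the piece, $\|\pi\|\le W$ and $\pi$ varies by at most 2.

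Consider the points $w\in R\,\mathbb Z^d$ with $w_i=0$ that lie within $3H$ of $\pi(e'(s_0))$ for some $e'$ in the cluster. For each of them we create a *long box*. Its *side facets* are $\pm(\pi_j-w_j)$ for $j\ne i$, and its *end facets* are $\alpha-a$ and $a-\beta$. Its *end zones* are its parts with $a\le\alpha+H$ or $a\ge\beta-H$.

**Small boxes.** Obtain $E_0$ from $E$ by removing the parts with $\alpha+H<a<\beta-H$ from the pieces of all long clusters. Then $E_0$ consists of $n^{O(1)}$ points and segments of length $n^{O(1)}$.

Sample these at unit steps, and add to each sample all integer vectors of norm at most $4H+1$. From the resulting points select greedily a maximal $R/2$-separated set. For each selected point $q$ create a *small box* with facets $\pm(p_j-q_j)$.

Small boxes have diameter at most $4R$. Their cores cover the $4H$-neighborhood of $E_0$, and their hulls lie in its $5H$-neighborhood. Altogether there are $n^{O(1)}$ boxes.

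**Lemma 1.** *The following holds for every choice of thresholds.*

(a) *An edge within $90H$ of the hull of a long box belongs to the cluster of that box. No vertex is that close.*

(b) *A point with $\alpha\le a\le\beta$ within $H+1$ of a piece of a long cluster is interior to a long box of that cluster.*

(c) *The end zones are covered by small boxes. Every point within $H$ of $E$ lies in a box.*

(d) *If a simplex $\tau$ meets the hull of a long box in a point $p$, then its affine hull contains, at each level in $[\alpha-3R,\beta+3R]$, a point $p'$ with $\|\pi(p')-\pi(p)\|\le2$.*

(e) *Each hull meets $O(1)$ other hulls, with a constant independent of $c_0$.*

(f) *For each hull there is a ball of radius $4R$ that meets all triangles meeting the hull.*

*Proof.* Let $p$ lie in the hull of a long box. Some piece $e'$ of the cluster has a point at the same level as $p$ and at distance at most $3R+3H+2\le4H$. Moreover,
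$$\lambda(p)-s_0\ge a(p)/\Lambda-\|\pi(p)\|\ge W,$$
and likewise $s_1-\lambda(p)\ge W$. So the $90H$-neighborhood of the hull lies in the interior of the slab. The separation of clusters now gives (a).

For a point as in (b), the value of $\pi$ is within $2H+4$ of some $\pi(e'(s_0))$. The nearest grid point $w$, at distance at most $R/2$, therefore has a box. This proves (b).

A point of an end zone is within $4H$ of $E_0$, by the first paragraph. A point within $H$ of $E$ is either within $H$ of $E_0$ or covered by (b). This proves (c).

In (d), inequalities (1) and (2) give $\|p-e(\lambda(p))\|\le8\Lambda H+W/2\le W$. Move from $p$ along the vector $z'$ of Claim 1. This vector changes $a$ by at least $\|z_e\|-1\ge\beta-\alpha+6R$, and it changes $\pi$ by at most 2.

For (e), note that hulls of different clusters are at least $80H$ apart, by (a). By packing, a small hull meets $O(1)$ hulls, and a long hull meets $O(1)$ long hulls. If a long hull meets a small hull in $p$, then $p$ is within $5H$ of $E_0$. By (a), $a(p)\le\alpha+6H$ or $a(p)\ge\beta-6H$. These two parts of the long hull have diameter $O(R)$, so they meet $O(1)$ small hulls.

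Statement (f) is clear for small boxes. For a long box, move from $p$ towards level $\alpha$ as in (d). If the triangle is left on the way, this happens through an edge of the cluster, by (a), and we continue along that edge. We reach a point of the triangle with $a=\alpha$ and $\|\pi-w\|\le3R+4\le4R$. $\square$

### 2.2 Choosing the thresholds

We want the boxes to be in general position with a margin:

> **(G)** Let $\tau$ be a $j$-dimensional simplex of $K$ or $L$. Let $J$ be a set of $j+1$ facets, belonging to one or several boxes whose hulls have a common point on $\tau$. Then no point $p$ in the affine hull of the image of $\tau$ satisfies $|\ell(p)-t_\ell|\le3$ for all $\ell\in J$.

**Lemma 2.** *If $c_0$ is large enough and no hull meets more than $k$ triangles, then thresholds satisfying (G) can be found in polynomial time.*

*Proof.* A *group* is a set $J$ of at most three facets whose hulls have a common point. By Lemma 1(e), each facet lies in at most $b=O(1)$ groups.

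Choose the thresholds independently and uniformly. For a group $J$, at most $3k$ simplices are relevant to (G). The functions in $J$ map the affine hull of each of them into a hyperplane of $\mathbb R^J$. Consider a line parallel to the axis on which the normal of this hyperplane is largest. It contains at most 19 integer points within distance 3 of the hyperplane. Hence $J$ violates (G) with probability at most $57k/R$.

Now fix the thresholds one at a time. By Markov's inequality, some value of the next threshold multiplies the conditional failure probability of each of its groups by at most $b+1$. We can find this value by enumeration, since each probability involves at most $(R+1)^3$ cases.

In the end every group has failure probability at most $57(b+1)^3/c_0$. For large $c_0$ this is less than 1, so no group fails. $\square$

For a box $C$ let $F_C=\max_\ell(\ell-t_\ell)$. This function is 2-Lipschitz, negative inside $C$ and positive outside. Put $u_C=F_C\circ f$, and call $\{|u_C|\le3\}\subset S$ the *band* of $C$. Its image lies in the hull of $C$. The next lemma holds for $g$ as well.

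**Lemma 3.** *Assume (G).*

(a) *Each band is a product $\Gamma\times[-3,3]$ with second coordinate $u_C$, where $\Gamma$ is a compact 1-manifold. It meets $\partial S$ in $\partial\Gamma\times[-3,3]$.*

(b) *Two bands meet in finitely many disjoint parallelograms in the interior of $S$. Each is mapped bijectively onto $[-3,3]^2$ by $(u_C,u_{C'})$.*

(c) *No three bands have a common point.*

*Proof.* Cut each triangle into the maximal convex polygons on which $u_C$ is affine. At a corner lying in the relative interior of a $j$-simplex, at least $j+1$ facets attain the maximum in $F_C$. By (G), no corner lies in the band. So the band meets each polygon in a trapezoid made of level segments, or not at all. These trapezoids fit together as stated in (a).

By (G), a point in two bands lies on no edge, and both maxima are attained there by a single facet. Thus the intersection of the bands avoids the boundary of every polygon $P$ of the common subdivision. Extend $(u_C,u_{C'})$ affinely from $P$ to its plane. The preimage of $[-3,3]^2$ is convex and avoids $\partial P$. If it meets $P$, it is contained in $P$, and then the affine map is invertible. This proves (b). Part (c) is immediate from (G). $\square$

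### 2.3 Comparing the patterns

The *sign vector* of $x\in S$ lists the signs of all $u_C(x)$. It has one extra entry, which is $0$ on $\partial S$ and $+$ elsewhere. A *cell* is a connected component of a set of constant sign vector.

By Lemma 3, the entries vanishing at a point are, near that point, the signs of local coordinates. So the cells are *nodes* (two zeros), *arcs* (one zero; these may be circles), and *regions* (no zero). The closure of a region is a compact surface, and different cells with the same sign vector have disjoint closures. We direct each arc so that its vanishing entry is positive on its left.

**Definition 3.** The *pattern* of $f$ consists of the cells with their sign vectors and incidences, the starting node of each non-closed arc, and the genus of each region. The pattern of $g$ is defined with the same boxes.

**Lemma 4.** *Assume (G).*

(a) *If $\delta_F(f,g)<1/2$, the patterns are isomorphic.*

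(b) *If the patterns are isomorphic, some orientation preserving homeomorphism $\varphi:S\to T$ preserves all sign vectors.*

*Proof.* (a) Identify $T$ with $S$ by a homeomorphism under which $\|f-g\|<1/2$, and put $v_C=F_C\circ g$. Then $|u_C-v_C|<1$.

For a sign vector $\omega$ and $0\le r\le3$, let $U_\omega(r)$ be the set of points satisfying
$$|u_C|\le r\ \text{ if }\omega_C=0,\qquad\omega_Cu_C\ge-r\ \text{ if }\omega_C\ne0,$$
and lying on $\partial S$ if the extra entry of $\omega$ is $0$. Define $V_\omega(r)$ in the same way from the $v_C$.

The set $U_\omega(0)$ is the disjoint union of the closures of the cells with sign vector $\omega$. By Lemma 3, passing to $U_\omega(r)$ thickens these closures disjointly within the bands. A node becomes a square, an arc becomes a strip or an annulus, and a region receives a collar. Cells on $\partial S$ are extended along $\partial S$. Hence all inclusions $U_\omega(r)\subset U_\omega(r')$ are homotopy equivalences, and the same holds for $V_\omega$. Now consider
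$$V_\omega(0)\subset U_\omega(1)\subset V_\omega(2)\subset U_\omega(3).$$
The composition of any two consecutive inclusions is a homotopy equivalence. So the middle inclusion has a left and a right homotopy inverse, and all three are homotopy equivalences.

Each component of $U_\omega(1)$ thus contains exactly one cell with sign vector $\omega$ from each pattern. We match these two cells. Their closures are homotopy equivalent.

Suppose $\omega'$ arises from $\omega$ by setting entries to zero. Then $U_{\omega'}(1)\subset U_\omega(1)$. In both patterns, an $\omega'$-cell is incident to precisely that $\omega$-cell which lies in the same component of $U_\omega(1)$. So the matching preserves incidences. Matched regions therefore have the same number of boundary circles. As they also have the same Euler characteristic, they have the same genus.

It remains to check directions. Two matched interior nodes lie in a square $\Sigma$ given by $|u_C|,|u_{C'}|\le1$. They are the only zeros in $\Sigma$ of $(u_C,u_{C'})$ and of $(v_C,v_{C'})$, respectively. On $\partial\Sigma$ the first map has norm 1, and the second differs from it by less than 1. So the two zeros have the same local degree. This degree and the sign vector of an incident arc determine whether the arc starts or ends at the node. For nodes on $\partial S$ the same argument applies with an interval in place of $\Sigma$.

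(b) Define $\varphi$ on the nodes, and then on the arcs, respecting directions. The sign vectors determine on which side of an arc a region lies. So $\varphi$ maps the boundary of each region to the boundary of its partner, preserving orientation. As the genera agree, this map extends over the region by the classification of surfaces. $\square$

### 2.4 Straightening the homeomorphism

For the homeomorphism of Lemma 4(b), the points $f(x)$ and $g(\varphi(x))$ lie in the same boxes. They may still be far apart if they lie only in long boxes, or in no box. We repair these two defects in turn.

**Lemma 5.** *If (G) holds and the patterns are isomorphic, there is an orientation preserving homeomorphism $\psi:S\to T$ such that $\|f(x)-g(\psi(x))\|\le13R$ whenever $f(x)$ or $g(\psi(x))$ is within $H$ of $E$.*

*Proof.* Take $\varphi$ from Lemma 4(b) and fix a long cluster. Let $I_j=[\alpha+jR,\beta-jR]$. Let $Y_j$ be the set of points in the long boxes of the cluster whose level lies in $I_j$.

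**The surfaces are products over the levels.** Call a facet $\ell$ *tight* at a point of its box where $\ell=t_\ell$. No side facet is tight at a point of an edge, and no two side facets of the cluster are tight at one point of a triangle. Otherwise Lemma 1(d) would move this point to the level at which an end facet equals its threshold, contradicting (G). There are also no vertices in long boxes.

It follows that the preimage of a long box in a triangle, restricted to the levels $I_0$, is empty or a trapezoid running from level $\alpha$ to level $\beta$. Each lateral side lies either on an edge or on a single side facet, and distinct lateral sides are disjoint. Hence
$$f^{-1}(Y_0)\cong M\times I_0$$
for a compact 1-manifold $M$, with the level as second coordinate.

The boundaries of the long boxes and $\partial S$ appear as lines $\{m\}\times I_0$ for finitely many points $m$, which include $\partial M$. These points, and the open intervals and circles left by removing them, are the *parts* of $M$. The product of a part with an interval of levels is a *strip*. The strips are the connected components of the sets on which the signs for the long boxes and the extra entry are constant. In the same way, $g^{-1}(Y_0)\cong M'\times I_0$.

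**The strips correspond.** If $f(x)$ or $g(\varphi(x))$ lies in an end zone, then both lie in one small box, so they differ by at most $4R$. For $X=M\times I_5$ this gives
$$M'\times I_{10}\ \subset\ \varphi(X)\ \subset\ M'\times I_1.$$
It also shows that the two ends of $X$ are mapped to levels at most $\alpha+9R$ and at least $\beta-9R$, respectively.

Since $\varphi$ preserves signs, it maps each strip $A\times I_5$ into a single strip $A'\times I_1$. The image meets $A'\times I_{10}$, because it joins levels on both sides of $I_{10}$. Likewise, $\varphi^{-1}$ maps each strip $A'\times I_{10}$ into a single strip of $X$. So $A\mapsto A'$ is a bijection of parts that preserves incidences. It is induced by a homeomorphism $\mu:M\to M'$. On parts that are circles we choose $\mu$ so that $\mu\times\mathrm{id}$ preserves the orientation of the surfaces.

**Redefining the map.** Put $\psi=\mu\times\mathrm{id}$ on $M\times I_{10}$, and $\psi=\varphi$ on the two ends of $X$. Extend $\psi$ monotonically along the strips that are lines.

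Of every other strip, a disk or an annulus remains at each end. The same is true of its $\varphi$-image, and $\psi$ already maps their boundaries to each other with the correct orientation. We extend it to a homeomorphism $X\to\varphi(X)$.

For $x\in X$, the points $f(x)$ and $g(\psi(x))$ lie in a common long box, and their levels differ by at most $9R$. So their distance is at most $13R$.

The frontier of $X$ also contains lines $\{m\}\times I_5$ with $m\in\partial M$. On each of them $\varphi^{-1}\psi$ is a homeomorphism fixing the endpoints. Attach a thin disk to the line outside $X$, and extend this homeomorphism to the disk so that it fixes the rest of its boundary. This defines $\psi$ on the disk.

The images of such a line under $f$ and $g\varphi$ lie in $Y_0$, but in the interior of no long box. By Lemma 1(a,b) they are farther than $H+1$ from $E$. If the disk is thin enough, its images under $f$ and $g\psi$ are therefore farther than $H$ from $E$.

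We do this for all long clusters, which involves disjoint parts of $S$, and put $\psi=\varphi$ elsewhere. Let $x$ be one of the remaining points, with $f(x)$ or $g(\varphi(x))$ within $H$ of $E$. By Lemma 1(c), both points lie in a common box. If it is long, then $f(x)\notin Y_5$ lies in an end zone. In either case they lie in a common small box, so their distance is at most $4R$. $\square$

**Lemma 6.** *Let distances be Euclidean, and let $\psi:S\to T$ be an orientation preserving homeomorphism. Suppose that $\|f(x)-g(\psi(x))\|\le\rho$ whenever $f(x)$ or $g(\psi(x))$ is within $1100\rho$ of $E$, where $\rho>0$. Then $\delta_F(f,g)=O(\rho)$.*

*Proof.* Scale so that $\rho=1$. Let $\Delta$ be a nondegenerate triangle of $K$, identified with its image. Tile its plane by regular hexagons of side length 100. Select the hexagons containing a point of $\Delta$ at distance at least 1000 from $E$.

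The selected hexagons stay at distance at least 800 from $E$, so they lie inside $\Delta$. The hypothesis applies to all points outside them, and to all points within 30 of the boundary of their union. It suffices to redefine $\psi$ on each component $P$ of this union, keeping $\psi(P)$ and $\psi|_{\partial P}$ unchanged.

**Reduction to the plane.** Let $P^+$ be the 30-neighborhood of $P$ in $\Delta$. By hypothesis, $g(\psi(P^+))$ avoids $E$. So $\psi(P^+)$ lies in a single nondegenerate triangle $\Delta'$ of $L$, which we also identify with its image.

Let $\Pi$ be the orthogonal projection from the plane of $\Delta'$ to the plane of $\Delta$, and put $\theta=\Pi\psi$. Then $\theta$ moves points within 30 of $\partial P$ by at most 1. Its image is thus not contained in a line. So $\Pi$ is bijective and $\theta$ is an embedding.

**Claim 2.** There is a homeomorphism $\theta':P\to\theta(P)$ that equals $\theta$ on $\partial P$ and moves every point by $O(1)$.

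The boundary of $P$ consists of disjoint simple polygons with angles of $120^\circ$ and $240^\circ$. Shift all sides inwards by 10 to obtain $P_1$. The segments joining the corners $v$ of $P$ to the corresponding corners $v_1$ of $P_1$ cut the remaining collar into quadrilaterals.

The $\theta$-image of the segment from $v$ to $2v_1-v$ starts outside $P_1$ and ends inside. Let $\gamma_v$ be its part up to the first point on $P_1$. That point is within 3 of $v_1$, and the curves $\gamma_v$ are pairwise disjoint.

The connected set $P_1$ meets $\theta(P)$ and avoids its boundary $\theta(\partial P)$, so it lies in the interior of $\theta(P)$. Each component of the complement of $P_1$ contains exactly one curve of $\theta(\partial P)$. Hence $\theta(P)$ consists of $P_1$ and one annulus along each of its boundary polygons.

The $\gamma_v$ cut these annuli into disks, one for each quadrilateral. The boundary of such a disk is within $O(1)$ of its quadrilateral. So is the disk itself, since it lies in the convex hull of its boundary.

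On $P_1$, let $\theta'$ be a self-homeomorphism, supported near the corners, that slides each $v_1$ to the endpoint of $\gamma_v$. Map $vv_1$ to $\gamma_v$, use $\theta$ on $\partial P$, and extend over the quadrilaterals by the Schoenflies theorem. This proves the claim.

Now replace $\psi$ on $P$ by $\Pi^{-1}\theta'$. With $y=\theta'(x)$ we have
$$\|x-\Pi^{-1}y\|\le\|x-y\|+\|y-\Pi^{-1}y\|.$$
The first term is $O(1)$. The second is a convex function of $y$. For $y=\theta(x')$ with $x'\in\partial P$, it is the distance of $\psi(x')$ from the plane of $\Delta$, which is at most 1. So it is at most 1 on all of $\theta(P)$. $\square$

### 2.5 Computing the approximation

---
**Algorithm 1**: ComparePatterns$(f,g)$

1. Find the least $k\in\{1,\dots,n\}$ for which no hull of the boxes of Section 2.1 meets more than $k$ triangles.
2. Choose thresholds for these boxes by Lemma 2.
3. Compute the patterns of $f$ and $g$.
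4. If they are isomorphic, accept and return $k$. Otherwise reject.
---

By Lemma 4(a), the algorithm accepts if $\delta_F<1/2$. If it accepts, Lemma 5 provides the hypothesis of Lemma 6 with $\rho=13\sqrt d\,R$, because $1100\rho\le H$. Then $\delta_F\le c_1k$ for a constant $c_1$.

Lines 1–3 take polynomial time, as a pattern is obtained by overlaying polynomially many convex polygons in each triangle.

For line 4, form a graph with a vertex for each cell and an edge for each node–arc or arc–region incidence. It can be drawn on the surface without crossings. The remaining data of the pattern are labels, which can be encoded by subdividing edges and attaching trees. So line 4 is an isomorphism test for graphs whose genus is at most that of $S$. This takes polynomial time for fixed genus [Mil80], and quasi-polynomial time in general [Bab16].

Write Test$(\delta)$ for ComparePatterns$(f/\delta,g/\delta)$. To search over $\delta$ we need a starting value.

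**Lemma 7.** *One can compute in polynomial time a rational $\delta_0>0$ such that Test$(\delta)$ gives the same answer for all $0<\delta\le\delta_0$.*

*Proof.* Instead of scaling the surfaces, multiply all lengths in the construction by $\delta$. The function $\lambda$, the unit directions of the edges, and the linear parts of the facets do not depend on $\delta$.

Each event, sample point, facet offset, and vertex of the overlay arises from the input by a bounded number of steps of two kinds. One is a linear combination with coefficients independent of $\delta$. The other is a linear program of bounded size in which only the right-hand side depends on $\delta$. All integer multipliers range over sets of polynomial size and are selected by comparisons.

Hence every test involving $\delta$ asks for the sign of some $A+B\delta$. The lengths of the rationals $A,B$ are bounded by a fixed polynomial in the input length. None of these signs changes on $(0,2^{-Q}]$, for a suitable polynomial $Q$ in the input length. $\square$

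---
**Algorithm 2**: ApproximateFrechet$(f,g)$

1. If Test$(\delta_0)$ accepts, output 0.
2. Otherwise run Test$(\delta)$ for $\delta=2\delta_0,4\delta_0,\dots$ until it accepts, returning some $k$.
3. Output $\tilde\delta=c_1k\delta$.
---

If line 1 outputs 0, then $\delta_F\le c_1n\delta$ for all small $\delta$, so $\delta_F=0$. Otherwise, line 2 stops at the latest when $\delta$ exceeds twice the diameter of the input. This takes polynomially many rounds. Since Test$(\delta/2)$ rejected, $\delta\le4\delta_F$. Thus
$$\delta_F\le\tilde\delta\le4c_1k\,\delta_F,\qquad k\le n.$$
Finally, suppose no ball of radius $16c_0k'\delta_F\ge4c_0k'\delta$ meets more than $k'$ triangles. By Lemma 1(f), Algorithm 1 then chooses $k\le k'$. This proves Theorem 1.

## 3 Optimality of the linear factor

A *terrain* is a surface $x\mapsto(x,f(x))$ in $\mathbb R^3$, where $f:[0,1]^2\to\mathbb R$ is piecewise linear. In the problem GapCVP$_\gamma$ we are given a rational lattice of rank $m$ and a target vector. We must distinguish targets at Euclidean distance at most 1 from the lattice from those at distance more than $\gamma(m)$. Our second main result is the following.

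**Theorem 2.** *Suppose that, for some $\varepsilon>0$, the Fréchet distance of terrains with $n$ triangles can be approximated within a factor $n^{1-\varepsilon}$ in polynomial time. Then GapCVP$_\gamma$ can be solved in polynomial time for some polynomial $\gamma$.*

The best known polynomial time factor for GapCVP is $2^{O(m\log\log m/\log m)}$ [MV13]. A polynomial factor would carry over to the shortest vector problem [GMSS99]. The hardness of that problem for polynomial factors is a basic assumption of lattice cryptography [Ajt96].

The reduction must spend only a *linear* number of triangles on the gap. We first pass, by standard arguments, to a system of equations whose size depends only on the rank.

### 3.1 From lattices to linear equations

**Lemma 8.** *Given a lattice of rank $m$ and a target at distance $\Delta$ from it, one can in polynomial time either establish $\Delta>1$, or establish $\Delta\le2$, or compute $A\in\{0,1,2\}^{p\times q}$ and $b\in\{0,\dots,2q\}^p$ with $p,q\le m^{O(1)}$ such that:*

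(a) *If $\Delta\le1$, then $Ax=b$ has a solution in $\{0,1\}^q$.*

(b) *If $Ax=b$ has an integer solution with $\|x\|_\infty\le\Gamma$, where $1\le\Gamma\le2^{m/2}$, then $\Delta=O(\sqrt m\,\Gamma)$.*

*Proof.* We may assume that $m$ is large. Compute an LLL-reduced basis $v_1,\dots,v_m$ [LLL82]. Its Gram–Schmidt lengths satisfy $\beta_{i+1}\ge\beta_i/\sqrt2$, and its Gram–Schmidt coefficients are at most $1/2$ in absolute value.

Let $l$ be the last index with $\beta_l\le2$, or 0 if there is none. If $\Delta\le1$, the coefficients of $v_m,\dots,v_{l+1}$ in a closest vector are determined by successive rounding. Subtract this combination from the target. If the result is farther than 1 from the span of $v_1,\dots,v_l$, then $\Delta>1$. Otherwise project it to that span.

Next let $j\le l$ be maximal with $\beta_1,\dots,\beta_j<1/m$. Project the target and $v_{j+1},\dots,v_l$ to the orthogonal complement of $v_1,\dots,v_j$. The new distance $\Delta'$ is at most 1 if $\Delta\le1$, and always $\Delta\le\Delta'+2$. If $j=l$, we have $\Delta\le2$.

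The remaining Gram–Schmidt lengths lie between $2^{-m}/m$ and $2^{m+1}$. In the Gram–Schmidt frame, the basis matrix $B$ and its inverse therefore have norm $2^{O(m)}$. So does the target $t$, after subtracting a lattice vector.

Round $B$ and $t$ to multiples of $2^{-h}$ for a sufficiently large $h=O(m)$. This changes $By-t$ by at most 1 whenever this vector has norm at most $2^m$ before or after rounding. Multiply by $2^h$ to make $B$ and $t$ integral.

If $\Delta\le1$, there are now integer vectors $y,w$ with
$$By-t=w,\qquad\|w\|_\infty\le2^{h+1},\qquad\|y\|_\infty\le2^{O(m)}.$$
Shift the entries of $y$ and $w$ by these bounds and write them in binary, with one variable per digit. This gives linear equations that have a 0/1 solution if $\Delta\le1$. An integer solution bounded by $\Gamma$ gives $\|w\|_\infty=O(2^h\Gamma)$, and hence $\Delta=O(\sqrt m\,\Gamma)$.

It remains to reduce the coefficients. Consider an equation $\sum_{j=1}^rc_jx_j=c_0$. Write $c_j=\sum_ic_{ji}2^i$ with $c_{ji}\in\{0,\pm1\}$, and replace the equation by
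$$\sum_jc_{ji}x_j+\kappa_i-2\kappa_{i+1}=c_{0i}\qquad\text{for each digit }i,$$
where the first and last carries $\kappa_i$ are zero. These equations imply the old one. A 0/1 solution of the old one has integer carries with $|\kappa_i|\le r+1$. So we write each carry as a difference of two sums of $r+1$ new variables.

Finally, remove negative coefficients by means of variables $\bar x_j$ with $x_j+\bar x_j=1$. If some right-hand side now lies outside $[0,2q]$, there is no 0/1 solution, and $\Delta>1$. $\square$

### 3.2 From linear equations to terrains

**Lemma 9.** *Given $A,b$ as in Lemma 8 and an integer $\gamma\ge1$, one can construct piecewise linear functions $f,g:[0,1]^2\to\mathbb R$ with $O(p^2q\gamma)$ triangles, in time polynomial in this number, such that:*

(a) *If $Ax=b$ has a 0/1 solution, then $\delta_F(f,g)\le1$.*

(b) *If $\delta_F(f,g)<\gamma$, then $Ax=b$ has an integer solution with $\|x\|_\infty\le\gamma+1$.*

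*Proof.* A *peak* is a pyramid over a small square at height 0. It has *type* $i$ if its height is $2\gamma i$.

An *island of depth* $r$ occupies a larger square. The function is 0 on its boundary and descends to $-r$ along a concentric square, the *moat*. It then rises to an inner *plateau* at height 0, which carries peaks.

An island for column $j$ has $A_{ij}$ places for peaks for each row $i$. In *state* $(r,\eta)$ it has depth $r$, and its peaks for row $i$ have height $\min(\eta,2\gamma i)$. Number the states $0,\dots,N$ along the following path of unit steps:
$$(0,0)\ \to\ (5\gamma,0)\ \to\ (5\gamma,2\gamma p)\ \to\ (0,2\gamma p).$$
So first the moat is dug, then the peaks grow, and then the moat is filled. All islands of one column have the same ground plan, and consecutive states differ pointwise by at most 1.

For each column, $f$ has one island in each of the states $1,\dots,N$, and $g$ has one in each of the states $1,\dots,N-1$. In addition, $g$ has $b_i$ free peaks of type $i$. These objects occupy disjoint squares in the interior of $[0,1]^2$, and both functions vanish elsewhere. As $N=O(p\gamma)$, the size is as stated.

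(a) If $x_j=0$, map each island of column $j$ to the island of $g$ in the preceding state, using an empty square for state 0. If $x_j=1$, map the islands in states below $N$ to those in the same state. The island in state $N$ has no moat, and we map its peaks to free peaks of the same types. Since $Ax=b$, this can be done using each free peak exactly once.

These maps between disjoint squares extend to an orientation preserving homeomorphism of $[0,1]^2$. Under it, the two functions differ by at most 1.

(b) Let $\sigma$ be a homeomorphism with $|f-g\sigma|<\gamma$. From now on we count only peaks of positive height. Their open bases are the components of $\{f>0\}$ and of $\{g>0\}$.

The *top* of a peak is its part of height at least $\gamma$. A top is connected, so $\sigma$ or $\sigma^{-1}$ maps it into a single peak of the other function. Call two peaks *partners* if their tops meet under $\sigma$. Then each peak has at most one partner, each peak of height at least $2\gamma$ has one, and the heights of partners differ by less than $\gamma$.

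The *depth* of a peak is that of its island, or 0 for a free peak. It is the least $r\ge0$ such that the peak can be joined to the boundary of the unit square at heights at least $-r$. So the depths of partners also differ by less than $\gamma$.

Call a peak *shallow* if its depth is at most $3\gamma$. All peaks of depth less than $5\gamma$ are fully grown. Hence each shallow peak has a partner of the same type.

Suppose a shallow peak has a partner that is not shallow. Its depth then lies in $(2\gamma,3\gamma]$. The plateau of its island is connected and is mapped to heights above $-\gamma$. So its image cannot cross the moat around the partner. It follows that *all* peaks of the island have their partners on that same island, and none of these partners is shallow.

Let $y_j$ and $y'_j$ be the numbers of such islands for column $j$ in $f$ and in $g$. There is at most one for each depth in $(2\gamma,3\gamma]$, so $0\le y_j,y_j'\le\gamma$.

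By construction, $f$ has $\sum_jA_{ij}-b_i$ more shallow peaks of type $i$ than $g$. Pairs of shallow partners cancel in this count. Therefore
$$\sum_jA_{ij}-b_i=\sum_jA_{ij}(y_j-y'_j)\qquad\text{for all }i,$$
and $x_j=1-y_j+y'_j$ is the required solution. $\square$

We can now prove Theorem 2. In each of the norms $L_1$, $L_2$ and $L_\infty$, the Fréchet distance of the terrains of $f$ and $g$ lies between $\delta_F(f,g)$ and $\delta_F(f,g)+2$. Lemmas 8 and 9 produce terrains with $n\le m^{c}\gamma$ triangles, for an absolute constant $c$. We may assume $\varepsilon<1$, and choose $\gamma=m^{O(1/\varepsilon)}$ so that
$$3\,(m^c\gamma)^{1-\varepsilon}<\gamma.$$
Run the assumed algorithm on these terrains. If $\Delta\le1$, it returns a value less than $\gamma$. Conversely, if it returns a value less than $\gamma$, then $\delta_F(f,g)<\gamma$, and so $\Delta=O(\sqrt m\,\gamma)$. This solves GapCVP within a polynomial factor in polynomial time, which proves Theorem 2.
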